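\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lev}{{\rm lev}}
\newcommand{\diam}{{\rm diam}}

\title{Polylogarithmic Embeddings for Unions of Euclidean Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a metric space is covered by $k$ pieces, each isometric to a subset of Euclidean space, of arbitrary size and dimension. How well does the whole space embed into $\ell_2$? If the pieces are single points, the answer is $\Theta(\log k)$. The general question was posed by Makarychev and Makarychev. The best bound so far, $O(k^{1.128}\log k)$, is due to Chakarov, Mahabadi, Makarychev and Vakilian.

We improve this bound exponentially, and show that the right answer is polylogarithmic in $k$. Specifically, we obtain:
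\begin{itemize}
\item An embedding of any union of $k$ Euclidean metrics into $\ell_2$ with distortion $O(\log^2 k)$.
\item An extension of any Lipschitz map into $\ell_2$ to $k$ additional Euclidean pieces, with loss $O(\log^{3/2}k)$.
\item For a Euclidean terminal set $K\subseteq X$ such that $X\setminus K$ is a union of $k$ Euclidean pieces, a single embedding that is isometric on $K$, has distortion $O(1)$ on $K\times X$, and has distortion $O(\log^2k)$ on $X\times X$.
\end{itemize}
\end{abstract}

\section{Introduction}

Bourgain \cite{B85} proved that every $n$-point metric embeds into $\ell_2$ with distortion $O(\log n)$, and Linial, London and Rabinovich \cite{LLR95} showed that this is optimal. A recurring goal since then has been to replace $n$ by a parameter that measures only the difficult part of the input. In the {\em terminal embeddings} of Elkin, Filtser and Neiman \cite{EFN17}, this parameter is the size of a distinguished set $K\subseteq X$, and only pairs in $K\times X$ have to be preserved.

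Elkin and Neiman \cite{EN18} made terminal embeddings near isometric for doubling metrics. They also asked what can be done when only a part of the space has good geometry. They showed that for embeddings into $\ell_\infty$ it suffices that $K$ be doubling. For $\ell_2$ they noted an obstruction: adding one point to a Euclidean set can force distortion $\sqrt2$. So there is a price for attaching Euclidean sets to one another, and the basic question is how this price accumulates.

Call a subset of a metric space {\em Euclidean} if it embeds isometrically into $\ell_2$. Let $D_k$ be the smallest distortion with which every union of $k$ Euclidean sets embeds into $\ell_2$. Nothing is assumed about distances between different pieces, except for the triangle inequality. Even the finiteness of $D_2$ is not obvious. It was established by Makarychev and Makarychev \cite{MM16}, who thereby answered a question of Naor, and who asked for the growth of $D_k$ \cite[Question 6]{MM16}. Iterating their theorem gives a bound exponential in $k$. Recently, Chakarov, Mahabadi, Makarychev and Vakilian \cite{CMMV26} proved $D_k=O(k^{1.128}\log k)$. They also obtained distortion $O(\log k)$ under the stronger hypothesis that each piece remains Euclidean after any two further points are added to it. The known lower bound is $\Omega(\log k)$, so an exponential gap remained.

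In this paper we prove that
\[
D_k=O(\log^2 k)~.
\]
Thus Bourgain's theorem survives, up to one logarithmic factor, when each point is replaced by an entire Euclidean set. The main ingredient is a Lipschitz extension theorem. A map into $\ell_2$, defined on an arbitrary metric space, extends to $k$ additional Euclidean pieces with loss $O(\log^{3/2}k)$.

We deduce terminal embeddings in two settings. If $K$ is a union of $k$ Euclidean sets and $X$ is arbitrary, the terminal distortion is $O(\log^2k)$, however large $K$ is. If instead $X\setminus K$ is such a union, then any embedding of $K$ extends to $X$. Its distortion grows by a constant factor on $K\times X$, and by a factor $O(\log^2k)$ on the remaining pairs.

We do not determine whether $D_k=O(\log k)$. Our proof also uses that the pieces are exactly Euclidean, and not merely Euclidean up to a constant distortion.

\medskip\noindent{\bf Related Work:}
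When all of $X$ is Euclidean, terminal versions of the Johnson--Lindenstrauss lemma \cite{JL84} were proved in \cite{MMMR18,NN19}. The first of these papers introduced outer bi-Lipschitz extensions, and the second item of Theorem~\ref{thm:terminal} is an extension of this kind. Extending an embedding to $k$ additional {\em points} was studied in connection with outliers in \cite{CS24,CFST26}.

\subsection{Technical Overview}

The basic tool, which comes from \cite{MM16}, is to move points to their nearest neighbors in a Euclidean piece, and to apply Kirszbraun's extension theorem there. Each application multiplies the Lipschitz constant by a fixed factor. Even if the pieces could be handled in $O(\log k)$ rounds, these factors would compound to a power of $k$.

We avoid the compounding by keeping a bound with two parts. Roughly, the current map $F$ satisfies
\[
\|F(x)-F(y)\|\le\sqrt{a^2d(x,y)^2+\|\Psi(x)-\Psi(y)\|^2}+\mbox{additive error}~,
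\]
where $\Psi$ is an auxiliary map from {\em all} of $X$ into a Hilbert space. On each piece, the square root is again a Euclidean metric, no matter how large $\Psi$ is. So Kirszbraun's theorem carries $\Psi$ along at no cost. We show that the additive error can be reduced while multiplying $a$ and $\Psi$ by only $1+\epsilon$. The rest of the loss is paid by appending coordinates to $\Psi$. The size of the new coordinates does not depend on the old ones, so these payments add up rather than multiply.

Next, many pieces must be treated at once. Where the $j$-th nearest piece is strictly closer than the $(j+1)$-st, the set of the $j$ nearest pieces is locally constant. One step can therefore lower the error from the $(j+1)$-st distance to the $j$-th, everywhere in $X$ simultaneously. We run these steps within each of $m=O(\log k)$ random levels, chosen as in the distance oracle of Thorup and Zwick \cite{TZ05}, with $\epsilon=1/(mj^2)$. Then $a$ stays bounded in every outcome. Steps with large $j$ are expensive, but they affect a given point with probability $O(2^{-j})$, and only the expectation of the contribution of $\Psi$ matters.

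This yields an extension to $X$ of the isometry of each piece. To combine the $k$ extensions we sample pieces at geometric densities, as Bourgain samples points. Each extension is truncated so that it vanishes on the boundary of the Voronoi cell of its piece. This last part is in the spirit of the scale gluing of \cite{KLMN05}.

\section{Preliminaries}\label{sec:prem}

\subsection{Embeddings and Extensions}

Metric spaces are finite unless stated otherwise, and logarithms are to base 2. A map $f:X\to\ell_2$ has {\em distortion} $\alpha$ on a set of pairs if there is $c>0$ such that $d(x,y)\le c\|f(x)-f(y)\|\le\alpha\, d(x,y)$ for all these pairs. Direct sums of Hilbert spaces are orthogonal, and vectors $e_i$ with distinct indices are orthonormal.

We use Kirszbraun's theorem \cite{K34}: an $L$-Lipschitz map from a subset of a Hilbert space $H$ to a Hilbert space $H'$ has an $L$-Lipschitz extension from $H$ to $H'$. We also use the inequality
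\begin{equation}\label{eq:young}
(u+v)^2\le(1+\epsilon)\left(u^2+v^2/\epsilon\right)\qquad(\epsilon>0)~.
\end{equation}

Throughout, $U_1,\dots,U_k$ are nonempty Euclidean subsets of $X$, called {\em pieces}, where $k\ge2$. Set $m=\lceil\log k\rceil+1$. Let $f_i:U_i\to\ell_2$ be an isometric embedding, let $d_i(x)=d(x,U_i)$, and let $p_i(x)$ be a point of $U_i$ nearest to $x$.

\subsection{Truncation}

Gaussian kernels can be used to truncate Euclidean distances at a fixed radius \cite{S38,MN04}. We need a version in which the radius varies.

\begin{claim}\label{cl:trunc}
For every Hilbert space $H$ there is a map $T$ from $[0,\infty)\times H$ to a Hilbert space such that $R\le\|T(R,u)\|\le2R$ and
\[
\max\left\{|R-R'|,\ \tfrac1{10}\min\{R,\|u-u'\|\}\right\}\ \le\ \|T(R,u)-T(R',u')\|\ \le\ 3|R-R'|+2\|u-u'\|~.
\]
\end{claim}
\begin{proof}
By \cite{S38}, for each $\sigma>0$ there are unit vectors $\gamma_\sigma(u)$, $u\in H$, with $\langle\gamma_\sigma(u),\gamma_\sigma(u')\rangle=e^{-\|u-u'\|^2/\sigma^2}$. Let $\alpha_\sigma(R)=\max\{0,\sigma-|R-2\sigma|\}$, and define
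\[
T(R,u)=R\oplus\bigoplus_{\sigma\in\{2^n:\,n\in\mathbb{Z}\}}\alpha_\sigma(R)\gamma_\sigma(u)~.
\]
The coefficient $\alpha_\sigma(R)$ is at most $\min\{\sigma,R/2\}$. It is nonzero only if $R/3<\sigma<R$, which holds for at most two values of $\sigma$. This gives the bounds on the norm.

Changing only $R$ moves $T$ by at most $\sqrt5|R-R'|$. Changing only $u$ moves it by at most $2\|u-u'\|$, since $\|\gamma_\sigma(u)-\gamma_\sigma(u')\|^2\le2\|u-u'\|^2/\sigma^2$.

The first coordinate gives the lower bound $|R-R'|$. For $R>0$, choose $\sigma$ with $4\sigma/3\le R<8\sigma/3$, so that $\alpha_\sigma(R)\ge\sigma/3$. The distance from $\alpha_\sigma(R)\gamma_\sigma(u)$ to the line spanned by $\gamma_\sigma(u')$ is at least
\[
\frac\sigma3\sqrt{1-e^{-2\|u-u'\|^2/\sigma^2}}\ \ge\ 0.3\min\{\sigma,\|u-u'\|\}\ \ge\ 0.1\min\{R,\|u-u'\|\}~.\qedhere
\]
\end{proof}

\subsection{Gaps and Leaders}\label{sec:gaps}

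Fix $S\subseteq[k]$ and a 1-Lipschitz function $\rho:X\to[0,\infty)$. The {\em radii} of $(S,\rho)$ are the functions
\[
r_j(x)=\min\left\{\rho(x),\ \mbox{the $j$-th smallest of the numbers $d_i(x)$, $i\in S$}\right\}\qquad(j\ge1)~.
\]
Numbers are counted with multiplicity, and the second term is $\infty$ if $j>|S|$. Each $r_j$ is 1-Lipschitz, and $r_1\le r_2\le\dots\le r_{k+1}=\rho$.

The {\em $j$-th gap} is the 2-Lipschitz function $g=r_{j+1}-r_j$. If $g(x)>0$, then the set $J(x)=\{i\in S:d_i(x)\le r_j(x)\}$ has exactly $j$ elements, and every other $i\in S$ has $d_i(x)\ge r_{j+1}(x)$. In this case the {\em leader} $\iota(x)$ is the smallest index in $J(x)$. If $g(x)=0$, set $\iota(x)=1$.

\begin{claim}\label{cl:gap}
Let $u_1,\dots,u_k:X\to H$ be $L$-Lipschitz maps into a Hilbert space, and let $M>0$. Then the map
\[
x\mapsto e_{\iota(x)}\otimes T\left(Mg(x),u_{\iota(x)}(x)\right)
\]
is $(6M+2L)$-Lipschitz.
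\end{claim}
\begin{proof}
If $\iota(x)=\iota(y)$, this follows from Claim~\ref{cl:trunc}. Otherwise the images are at distance at most $2M(g(x)+g(y))$, so it suffices to show that $g(x)+g(y)\le2d(x,y)$. If one of the gaps is zero, this holds because $g$ is 2-Lipschitz. If both are positive, then $J(x)$ and $J(y)$ are distinct sets of the same size. Take $i\in J(x)\setminus J(y)$ and $i'\in J(y)\setminus J(x)$. Then
\[
g(x)+g(y)\le\left(d_{i'}(x)-d_i(x)\right)+\left(d_i(y)-d_{i'}(y)\right)\le2d(x,y)~.\qedhere
\]
\end{proof}

\section{Embeddings for Unions of Euclidean Metrics}\label{sec:main}

The following is the central result of the paper.

\begin{theorem}\label{thm:main}
If $X=U_1\cup\dots\cup U_k$ and each $U_i$ is Euclidean, then $X$ embeds into $\ell_2$ with distortion $O(\log^2k)$.
\end{theorem}

\begin{corollary}
If such a space has $n$ points, then an embedding with distortion $O(\log^2k)$ and dimension $O(\log n)$ can be found in randomized polynomial time, without knowing the pieces. Theorem~\ref{thm:main} also holds for infinite $X$, with a Hilbert space as the target.
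\end{corollary}
\begin{proof}
Compute a nearly optimal embedding by semidefinite programming \cite{LLR95}, and apply \cite{JL84}. For the second statement, recall that by compactness the Hilbert distortion of a space is the supremum of those of its finite subsets.
\end{proof}

We derive Theorem~\ref{thm:main} in Section~\ref{sec:glue} from the next theorem, whose proof occupies Sections~\ref{sec:construction} and~\ref{sec:analysis}.

\begin{theorem}\label{thm:ext}
Let $X=A\cup U_1\cup\dots\cup U_k$, where $A\ne\emptyset$ is arbitrary and each $U_i$ is Euclidean. Every 1-Lipschitz map $f:A\to\ell_2$ has an $O(\log^{3/2}k)$-Lipschitz extension $F:X\to\ell_2$, which moreover satisfies
\[
\|F(x)-f(v)\|\le O(\sqrt{\log k})\cdot d(x,v)\qquad\mbox{for all $x\in X$ and $v\in A$.}
\]
\end{theorem}

\subsection{Construction}\label{sec:construction}

Let $a>0$, let $\Psi$ map $X$ into a Hilbert space, and let $r:X\to[0,\infty)$. We say that $F:X\to\ell_2$ is {\em $(a,\Psi,r)$-controlled} if for all $x,y\in X$,
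\begin{equation}\label{eq:control}
\|F(x)-F(y)\|\le N(x,y)+4a\left(r(x)+r(y)\right)~,
\end{equation}
where
\[
N(x,y)=\sqrt{a^2d(x,y)^2+\|\Psi(x)-\Psi(y)\|^2}~.
\]
We start from the nearest point extension of $f$, and lower $r$ to zero in a sequence of steps.

\subsubsection{Smoothing Step}

\begin{lemma}\label{lem:step}
Let $0\le\tilde r\le r$ be functions on $X$, and put $g=r-\tilde r$. Let $\iota:X\to[k]$ satisfy $d_{\iota(x)}(x)\le\tilde r(x)$ whenever $g(x)>0$. Define
\[
\Theta(x)=e_{\iota(x)}\otimes T(g(x),r(x))~,
\]
where $T$ is given by Claim~\ref{cl:trunc} for $H=\mathbb{R}$. If $F$ is $(a,\Psi,r)$-controlled and $0<\epsilon\le1$, then there is an $(\tilde a,\tilde\Psi,\tilde r)$-controlled map $\tilde F$, where
\[
\tilde a=(1+\epsilon)a~,\qquad\tilde\Psi=(1+\epsilon)\Psi\oplus\frac{500a}{\epsilon}\,\Theta~.
\]
Moreover, $\|\tilde F(x)-F(x)\|\le20a\,g(x)/\sqrt\epsilon$ for all $x\in X$.
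\end{lemma}

\begin{proof}
{\bf Smoothing along one piece.}
Fix $i$, and let $X_i=\{x:g(x)>0,\ \iota(x)=i\}$. For $x\in X_i$ put $h(x)=af_i(p_i(x))\oplus\Psi(x)$. Since $f_i$ is an isometry and $d(x,p_i(x))\le\tilde r(x)$, all $x,y\in X_i$ satisfy
\begin{equation}\label{eq:model}
\Big|\,\|h(x)-h(y)\|-N(x,y)\Big|\le a\left(\tilde r(x)+\tilde r(y)\right)~.
\end{equation}
Together with \eqref{eq:control}, this gives $\|F(x)-F(y)\|\le\|h(x)-h(y)\|+5a(r(x)+r(y))$. By \eqref{eq:young},
\[
\|F(x)-F(y)\|^2\le(1+\epsilon)\left(\|h(x)-h(y)\|^2+\frac{50a^2}\epsilon\left(r(x)^2+r(y)^2\right)\right)~.
\]
In other words, the assignment
\[
h(x)\oplus\sqrt{50/\epsilon}\;a\,r(x)\,e_x\ \longmapsto\ F(x)\qquad(x\in X_i)
\]
is a $\sqrt{1+\epsilon}$-Lipschitz map on a subset of a Hilbert space. Let $G$ be its Kirszbraun extension, and set $F^*(x)=G(h(x)\oplus0)$ for $x\in X_i$. The Lipschitz bound on $G$ and \eqref{eq:model} give, for $x,y\in X_i$,
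\begin{align}
\|F^*(x)-F(x)\|&\le10a\,r(x)/\sqrt\epsilon~,\label{eq:close}\\
\|F^*(x)-F^*(y)\|&\le\sqrt{1+\epsilon}\,N(x,y)+2a\left(\tilde r(x)+\tilde r(y)\right)~.\label{eq:smooth}
\end{align}
The sets $X_i$ are disjoint, so we may do this for every $i$. Where $g=0$, set $F^*=F$.

\medskip\noindent{\bf Interpolation.}
Let $\varphi(x)=\min\{1,2g(x)/r(x)\}$ if $g(x)>0$, and $\varphi(x)=0$ otherwise. Define
\[
\tilde F=(1-\varphi)F+\varphi F^*~.
\]
We have $\varphi r\le2g$, with equality where $\varphi<1$. The bound on $\|\tilde F(x)-F(x)\|$ thus follows from \eqref{eq:close}. We also have
\begin{equation}\label{eq:error}
4(1-\varphi)r+2\varphi\tilde r\le4\tilde r~.
\end{equation}
This is clear where $\varphi=1$. Elsewhere, the left-hand side is at most $4r-8g+4g=4\tilde r$.

Fix $x,y\in X$. Let $\mu=\min\{\varphi(x),\varphi(y)\}$ if $\iota(x)=\iota(y)$, and $\mu=0$ otherwise. If $\mu>0$ then $x$ and $y$ lie in the same set $X_i$, so \eqref{eq:smooth} applies to them. For $z\in\{x,y\}$ write
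\[
\tilde F(z)=(1-\mu)F(z)+\mu F^*(z)+(\varphi(z)-\mu)\left(F^*(z)-F(z)\right)~,
\]
and put $Q=(\varphi(x)-\mu)r(x)+(\varphi(y)-\mu)r(y)$. By \eqref{eq:control}, \eqref{eq:smooth} and \eqref{eq:close},
\begin{align}
\|\tilde F(x)-\tilde F(y)\|&\le\sqrt{1+\epsilon}\,N(x,y)+a\sum_{z\in\{x,y\}}\Big(4(1-\mu)r(z)+2\mu\tilde r(z)\Big)+\frac{10a}{\sqrt\epsilon}Q\nonumber\\
&\stackrel{\eqref{eq:error}}{\le}\sqrt{1+\epsilon}\,N(x,y)+4a\left(\tilde r(x)+\tilde r(y)\right)+\frac{14a}{\sqrt\epsilon}Q~.\label{eq:almost}
\end{align}

\medskip\noindent{\bf Paying for the interpolation.}
We claim that $Q\le22\|\Theta(x)-\Theta(y)\|$. There are two cases.
\begin{enumerate}
\item[Case 1:] $\iota(x)\ne\iota(y)$. Then $Q\le2g(x)+2g(y)$. The vectors $\Theta(x)$ and $\Theta(y)$ are orthogonal, so their distance is at least $\max\{g(x),g(y)\}$.
\item[Case 2:] $\iota(x)=\iota(y)$. If $\varphi(x)=\varphi(y)$ then $Q=0$, so by symmetry assume $\varphi(y)<\varphi(x)$. Then $\varphi(y)r(y)=2g(y)$, and
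\begin{align*}
Q&=\varphi(x)r(x)-\varphi(y)r(y)+\varphi(y)\left(r(y)-r(x)\right)\\
&\le2|g(x)-g(y)|+\min\{2g(y),|r(x)-r(y)|\}~.
\end{align*}
By Claim~\ref{cl:trunc}, this is at most $(2+20)\|\Theta(x)-\Theta(y)\|$.
\end{enumerate}
Finally, by \eqref{eq:young} and since $\sqrt2\cdot14\cdot22<500$,
\[
\left(\sqrt{1+\epsilon}\,N(x,y)+\frac{14a}{\sqrt\epsilon}Q\right)^2\le(1+\epsilon)^2N(x,y)^2+\left(\frac{500a}\epsilon\right)^2\|\Theta(x)-\Theta(y)\|^2~.
\]
The right-hand side equals $\tilde a^2d(x,y)^2+\|\tilde\Psi(x)-\tilde\Psi(y)\|^2$. So \eqref{eq:almost} shows that $\tilde F$ is $(\tilde a,\tilde\Psi,\tilde r)$-controlled.
\end{proof}

\subsubsection{Random Levels}

Give each $i\in[k]$ an independent random level $\lev(i)\in\{1,\dots,m\}$, with $\Pr[\lev(i)\le t]=2^{t-m}$ for $1\le t\le m$. For $0\le t\le m$ define
\[
\rho_t(x)=d\Big(x,\ A\cup\bigcup_{i:\,\lev(i)\le t}U_i\Big)~.
\]
Thus $\rho_0=d(\cdot,A)$ and $\rho_m\equiv0$.

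For $1\le t\le m$, apply Section~\ref{sec:gaps} with $S=\{i:\lev(i)=t\}$ and $\rho=\rho_{t-1}$. Denote the radii by $r_{t,j}$, and the $j$-th gap and leader by $g_{t,j}$ and $\iota_{t,j}$. Then
\[
\rho_{t-1}=r_{t,k+1}\ge r_{t,k}\ge\dots\ge r_{t,1}=\rho_t~.
\]

\subsubsection{Constructing the Extension}

Let $F_0(x)$ be the value of $f$ at a point of $A$ nearest to $x$. Then $\|F_0(x)-F_0(y)\|\le d(x,y)+\rho_0(x)+\rho_0(y)$, so $F_0$ is $(1,0,\rho_0)$-controlled.

For $t=1,\dots,m$, and within each $t$ for $j=k,k-1,\dots,1$, apply Lemma~\ref{lem:step} to the current map with
\[
r=r_{t,j+1}~,\qquad\tilde r=r_{t,j}~,\qquad\iota=\iota_{t,j}~,\qquad\epsilon=\epsilon_{t,j}=\frac1{mj^2}~.
\]
Let $\Theta_{t,j}$ be the map $\Theta$ of this step. Let $\hat F$ be the map obtained after the last step. It depends on the levels, which have finitely many outcomes. Our extension is $F=\E[\hat F]$.

\subsection{Analysis}\label{sec:analysis}

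All gaps vanish on $A$, so no step changes the values there, and $F$ extends $f$. The next claim says that steps with large $j$ rarely matter. Its first part is the bound on bunch sizes from \cite{TZ05}.

\begin{claim}\label{cl:rare}
For every $x\in X$:
\begin{enumerate}
\item $\Pr[g_{t,j}(x)>0]\le2^{1-j}$ for all $t$ and $j$.
\item $\E\big[\sum_{t,j}j\cdot g_{t,j}(x)\big]\le3\rho_0(x)$.
\end{enumerate}
\end{claim}
\begin{proof}
If $g_{t,j}(x)>0$, then at least $j$ pieces of level $t$ are strictly closer to $x$ than every piece of smaller level. For $t=1$, each piece has level 1 with probability $2^{1-m}\le1/k$. So the event has probability at most $\binom kjk^{-j}\le1/j!\le2^{1-j}$. For $t\ge2$, condition on the set of pieces of level at most $t$, and order them by distance from $x$, breaking ties by index. The first $j$ of them must all have level $t$, which has probability at most $2^{-j}$.

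For the second part we may assume $x\notin A$. The intervals $[r_{t,j}(x),r_{t,j+1}(x))$ have lengths $g_{t,j}(x)$, and they partition $[0,\rho_0(x))$. Fix $u$ in this range. The set $I=\{i:d_i(x)\le u\}$ is nonempty and does not depend on the levels. If $u$ lies in the interval indexed by $(t,j)$, then $t$ is the smallest level in $I$, and exactly $j$ members of $I$ have this level. Denote this number by $j(u)$. Then
\[
\sum_{t,j}j\cdot g_{t,j}(x)=\int_0^{\rho_0(x)}j(u)\,du~,
\]
and it remains to show that $\E[j(u)]\le3$. Since $\Pr[\lev(i)=t]\le2\Pr[\lev(i)=t-1]$ for $t\ge2$,
\begin{align*}
\E[j(u)]&=\sum_{i\in I}\sum_{t=1}^m\Pr[\lev(i)=t]\prod_{i'\in I\setminus\{i\}}\Pr[\lev(i')\ge t]\\
&\le|I|\,2^{1-m}+2\sum_{i\in I}\Pr\big[\lev(i)<\lev(i')\mbox{ for all }i'\in I\setminus\{i\}\big]\ \le\ 3~.\qedhere
\end{align*}
\end{proof}

\noindent{\bf Lipschitz Bound:}
We have $\prod_{t,j}(1+\epsilon_{t,j})\le e^{\pi^2/6}<6$. So $a\le6$ throughout the construction. In the final map $\Psi$, the coefficient of $\Theta_{t,j}$ is $500/\epsilon_{t,j}$ times a part of this product, and hence is at most $3000mj^2$. The final error function is $\rho_m\equiv0$. Therefore
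\[
\|\hat F(x)-\hat F(y)\|^2\le36\,d(x,y)^2+3000^2m^2\sum_{t,j}j^4\|\Theta_{t,j}(x)-\Theta_{t,j}(y)\|^2~.
\]
By Claim~\ref{cl:gap}, with $M=1$ and all $u_i$ equal to $r_{t,j+1}$, the map $\Theta_{t,j}$ is 8-Lipschitz. It vanishes wherever $g_{t,j}$ does. So Claim~\ref{cl:rare} gives
\[
\E\|\Theta_{t,j}(x)-\Theta_{t,j}(y)\|^2\le64\cdot2^{2-j}d(x,y)^2~.
\]
There are $m$ values of $t$, and $\sum_jj^42^{-j}$ converges. By Jensen's inequality,
\[
\|F(x)-F(y)\|^2\le\E\|\hat F(x)-\hat F(y)\|^2=O(m^3)\cdot d(x,y)^2~.
\]

\noindent{\bf Pairs in $X\times A$:}
By Lemma~\ref{lem:step}, step $(t,j)$ moves the image of $x$ by at most $120\sqrt m\cdot j\cdot g_{t,j}(x)$. Claim~\ref{cl:rare} then gives $\|F(x)-F_0(x)\|\le360\sqrt m\,\rho_0(x)$. For $v\in A$ we have $\rho_0(x)\le d(x,v)$ and $\|F_0(x)-f(v)\|\le2d(x,v)$. Hence
\begin{equation}\label{eq:kappa}
\|F(x)-f(v)\|\le\kappa\cdot d(x,v)~,\qquad\mbox{where }\kappa=362\sqrt m~.
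\end{equation}
This completes the proof of Theorem~\ref{thm:ext}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:glue}

For each $i\in[k]$, apply Theorem~\ref{thm:ext} with $A=U_i$ and $f=f_i$. This gives a $\Lambda$-Lipschitz map $F_i:X\to\ell_2$, where $\Lambda=O(m^{3/2})$. Applying \eqref{eq:kappa} to the pairs $(x,p_i(x))$ and $(y,p_i(y))$, we get for all $x,y\in X$ that
\begin{equation}\label{eq:sep}
\|F_i(x)-F_i(y)\|\ge d(x,y)-(\kappa+1)\left(d_i(x)+d_i(y)\right)~.
\end{equation}

Set $M=6(\kappa+1)\sqrt m=O(m)$. For $S\subseteq[k]$, apply Section~\ref{sec:gaps} with $\rho\equiv\diam(X)$ and $j=1$. Using the resulting $r_1$, $g=r_2-r_1$ and $\iota$, define
\[
\Phi_S(x)=Mr_1(x)\ \oplus\ e_{\iota(x)}\otimes T\left(Mg(x),F_{\iota(x)}(x)\right)~.
\]
For $0\le t<m$, let $S_t$ contain each $i\in[k]$ independently with probability $2^{-t-1}$. The embedding is
\[
\Phi=\bigoplus_{t=0}^{m-1}\bigoplus_{S\subseteq[k]}\sqrt{\Pr[S_t=S]}\;\Phi_S~,
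\]
so that $\|\Phi(x)-\Phi(y)\|^2=\sum_{t}\E\|\Phi_{S_t}(x)-\Phi_{S_t}(y)\|^2$.

\medskip\noindent{\bf Expansion Bound:}
By Claim~\ref{cl:gap}, every $\Phi_S$ is $(7M+2\Lambda)$-Lipschitz. So the Lipschitz constant of $\Phi$ is at most $\sqrt m\,(7M+2\Lambda)=O(m^2)$.

\medskip\noindent{\bf Contraction Bound:}
Fix $x\ne y$, and let $s=d(x,y)/(6(\kappa+1))$. For $0\le t\le m$, let $b_t$ be the minimum of $s$ and the $2^t$-th smallest of $d_1(x),\dots,d_k(x)$, with $b_t=s$ if $2^t>k$. Then $b_0=0$, because $x$ lies in a piece, and $b_m=s$. So the nonnegative numbers $w_t=b_{t+1}-b_t$, for $0\le t<m$, sum to $s$.

Consider $t$ with $w_t>0$. The set $I=\{i:d_i(x)\le b_t\}$ has at least $2^t$ elements. It is contained in $I'=\{i:d_i(x)<b_{t+1}\}$, which has fewer than $2^{t+1}$ elements. Hence $S_t\cap I'=\{i\}$ for some $i\in I$, with probability at least
\[
2^t\cdot2^{-t-1}\left(1-2^{-t-1}\right)^{2^{t+1}-1}\ge\frac1{2e}~.
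\]
Suppose that this happens. For $S=S_t$ we then have $r_1(x)=d_i(x)\le b_t\le s$ and $r_2(x)\ge b_{t+1}$. So $g(x)\ge w_t$ and $\iota(x)=i$. We bound $\delta=\|\Phi_S(x)-\Phi_S(y)\|$ from below in three cases.
\begin{enumerate}
\item[Case 1:] $r_1(y)>2s$. The first coordinate gives $\delta\ge Ms\ge Mw_t$.
\item[Case 2:] $g(y)=0$ or $\iota(y)\ne i$. The block of $\Phi_S(y)$ indexed by $i$ vanishes, so $\delta\ge Mg(x)\ge Mw_t$.
\item[Case 3:] Neither of the above holds. Then $d_i(y)=r_1(y)\le2s$, and \eqref{eq:sep} gives $\|F_i(x)-F_i(y)\|\ge d(x,y)/2$. By Claim~\ref{cl:trunc}, $\delta\ge\frac1{10}\min\{Mw_t,d(x,y)/2\}$.
\end{enumerate}
By the Cauchy--Schwarz inequality, $\sum_t(Mw_t)^2\ge M^2s^2/m=d(x,y)^2$. Consequently,
\[
\|\Phi(x)-\Phi(y)\|^2\ \ge\ \frac1{200e}\sum_{t=0}^{m-1}\min\left\{Mw_t,\frac{d(x,y)}2\right\}^2\ \ge\ \frac{d(x,y)^2}{800e}~.
\]
Thus $\Phi$ has distortion $O(m^2)=O(\log^2k)$.\qed

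\section{The case where only part of $X$ is a union}

We now return to terminal embeddings, and assume that only one of $K$ and $X\setminus K$ is covered by Euclidean pieces. Here $k$ still counts pieces, and the number of terminals is unrestricted.

\begin{theorem}\label{thm:terminal}
Let $(X,d)$ be a metric space, and let $K\subseteq X$ be nonempty.
\begin{enumerate}
\item If $K$ is a union of $k$ Euclidean sets, then there is a map $X\to\ell_2$ with distortion $O(\log^2k)$ on $K\times X$.
\item Suppose that $X\setminus K$ is a union of $k$ Euclidean sets, and let $f:K\to\ell_2$ have distortion $D$. Then there is a map $\hat f:X\to\ell_2\oplus\ell_2$ that equals $f\oplus0$ on $K$, has distortion $O(D)$ on $K\times X$, and has distortion $O(D\log^2k)$ on $X\times X$.
\end{enumerate}
\end{theorem}

In the second item one may take $D=1$ if $K$ is Euclidean, and $D=O(\sqrt{\log|K|})$ if $K$ is doubling \cite{GKL03}.

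\subsection{Proof of Theorem~\ref{thm:terminal}}

Let $q(x)$ be a terminal nearest to $x$, and let $r(x)=d(x,K)$. In each item, let $\Phi$ be the embedding of the union given by Theorem~\ref{thm:main}. Scale it so that it does not contract distances and is $L$-Lipschitz, where $1\le L=O(\log^2k)$.

The first item uses the hanging operation of \cite{EFN17,EN18}. Map $x$ to $\Phi(q(x))\oplus r(x)$. For $v\in K$, the distance between the images of $x$ and $v$ is at most $(2L+1)d(x,v)$. It is at least $\max\{d(q(x),v),r(x)\}\ge d(x,v)/2$.

For the second item, scale $f$ so that it does not contract distances and is $D$-Lipschitz. For $x,y\notin K$,
\[
\|f(q(x))-f(q(y))\|\le D\left(d(x,y)+r(x)+r(y)\right)\le2D\sqrt{\|\Phi(x)-\Phi(y)\|^2+r(x)^2+r(y)^2}~.
\]
By Kirszbraun's theorem, there is a $2D$-Lipschitz map $G$ with $G(\Phi(x)\oplus r(x)e_x)=f(q(x))$ for all $x\notin K$. Set $F(x)=G(\Phi(x)\oplus0)$ for $x\notin K$, and $F=f$ on $K$. Then
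\begin{equation}\label{eq:hang}
\|F(x)-f(q(x))\|\le2D\,r(x)\qquad\mbox{for all }x\in X~.
\end{equation}
Define $\hat f(x)=F(x)\oplus T(12D\,r(x),\Phi(x))$ for $x\notin K$, and $\hat f=f\oplus0$ on $K$.

\medskip\noindent{\bf Expansion Bound:}
On $X\setminus K$, the Lipschitz constant of $\hat f$ is at most $2DL+36D+2L=O(DL)$. For $x\notin K$ and $v\in K$, \eqref{eq:hang} gives $\|F(x)-f(v)\|\le4D\,d(x,v)$. The second component of $\hat f(x)$ has norm at most $24D\,d(x,v)$. So pairs in $K\times X$ expand by at most $28D$.

\medskip\noindent{\bf Contraction Bound:}
Fix $x\ne y$ with $r(x)\ge r(y)$. If $12D\,r(x)\le d(x,y)$, then \eqref{eq:hang} gives
\[
\|F(x)-F(y)\|\ge d(x,y)-(2D+1)\left(r(x)+r(y)\right)\ge d(x,y)/2~.
\]
Otherwise $x\notin K$, and we apply Claim~\ref{cl:trunc} to the second component. It contributes at least $12D\,r(x)>d(x,y)$ if $y\in K$, and at least $d(x,y)/10$ if $y\notin K$.\qed

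\subsubsection{Lower Bound}

A constant-degree expander on $k$ vertices is a union of $k$ one-point pieces, and requires distortion $\Omega(\log k)$ \cite{LLR95}. Hence
\[
\Omega(\log k)\le D_k\le O(\log^2k)~,
\]
and the factor $\log^2k$ in either item of Theorem~\ref{thm:terminal} cannot be replaced by $o(\log k)$.

The distortion on $K\times X$ in the second item cannot be made $1+\epsilon$, even when $D=1$ and there is only one piece. This is the example of \cite{EN18}: let $X$ be the 4-cycle, and let $K$ consist of three of its vertices. Then $K$ is Euclidean and every pair of distinct points contains a terminal, while $X$ requires distortion $\sqrt2$.

\end{document}
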